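\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Spinors, Theta Constants and the Hitchin System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a closed formula for the rank 2 Hitchin system in every genus, in both even and odd degree, as a sum over the spin structures of the curve. The same sum gives Hitchin's projectively flat connection at every level and the quantum Hamiltonians of Beilinson and Drinfeld. In genus 3 the system extends from the Coble quartic to the whole of ${\rm P}^7$.
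\end{abstract}

\section{Introduction}

The rank 2 Hitchin system takes one line to define: to a Higgs field $\Phi$ it associates the quadratic differential $\tr\Phi^2$. Writing it down is harder. The moduli space of bundles has natural projective coordinates in every genus, but the Hamiltonians have been known in these coordinates only in genus $2$, and the same is true of the connection which quantizes them. In~\cite{H21} Hitchin studied the quadratic map $\tr\Phi^2$ on one bundle at a time, in genus $2$ and $3$. Here we find it for all bundles at once and in every genus.

A stable bundle with trivial determinant on a curve of genus $g$ has homogeneous coordinates $x\in\C^{2^g}$, and a vector $p$ with $p\cdot x=0$ defines a Higgs field on it. Each even spin structure $\kappa$ has a theta constant $\theta_\kappa$ and a classical quadratic form $Q_\kappa$, which has integer coefficients independent of the curve. We shall prove that
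\[
\tr\Phi^2=-2^{1-g}\sum_{\kappa\ {\rm even}} d\log\theta_\kappa\; Q_\kappa(x)\,Q_\kappa(p),
\]
where a $1$-form on Teichm\"uller space is regarded as a quadratic differential, and that Hitchin's connection at level $k$ is
\[
d+\frac{2^{-g}}{k+2}\sum_{\kappa\ {\rm even}} d\log\theta_\kappa\; Q_\kappa(x)\,Q_\kappa(\partial/\partial x).
\]
So in any genus the connection has the form of the Knizhnik--Zamolodchikov equations, with constant matrices and logarithmic coefficients. In odd degree a bundle is a line in the same projective space, and the odd spin structures join the sum. These results are Theorems~\ref{even}, \ref{odd} and~\ref{conn}. We also treat the critical level and, in even degree, the curves on which a theta constant vanishes.

The method is to complete the Hamiltonian to a bilinear differential operator whose values are sections of the square of the determinant bundle. Such a section is determined by its restriction to the Kummer variety, and there the calculation is abelian.

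\section{Spinors and quadrics}
\subsection{Theta functions}

Let $C$ be a compact Riemann surface of genus $g\ge2$ with canonical bundle $K$. Fix a symplectic basis $A_j,B_j$ of its homology, with normalized holomorphic $1$-forms $\omega_i$ and period matrix $\tau$. The spin structures are labelled by $\kappa=(\epsilon,\delta)$ with $\epsilon,\delta\in\{0,1\}^g$, and are even or odd according to the parity of $\epsilon\cdot\delta$. For $u\in\C^g$ and $\sigma\in\Z_2^g$ put
\[
\theta_\kappa(u)=\sum_{n\in\Z^g+\epsilon/2}e^{\pi i\,n\cdot\tau n+2\pi i\,n\cdot(u+\delta/2)},\qquad
\Theta_\sigma(u)=\sum_{n\in\Z^g+\sigma/2}e^{2\pi i\,n\cdot\tau n+4\pi i\,n\cdot u}.
\]
The $\Theta_\sigma$ are a basis for the theta functions of order two. They are even and have no common zero, and we write $\Theta(u)\in\C^{2^g}$ for the vector which they form. The $\theta_\kappa(2u)$ are a basis for the theta functions of order four. When the argument of $\theta_\kappa$ or of one of its derivatives is omitted, it is $u=0$.

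Each spin structure gives a bilinear form on $\C^{2^g}$,
\[
Q_\kappa(x,y)=\sum_\sigma(-1)^{\sigma\cdot\delta}x_\sigma y_{\sigma+\epsilon},\qquad Q_\kappa(x)=Q_\kappa(x,x).
\]
The even $\kappa$ give a basis of the symmetric forms and the odd $\kappa$ a basis of the skew ones. We need two identities:
\begin{gather}
\sum_\kappa Q_\kappa(x,y)\,Q_\kappa(p,q)=2^g\,(p\cdot x)(q\cdot y),\label{fierz}\\
Q_\kappa\big(\Theta(u+v),\Theta(u-v)\big)=\theta_\kappa(2u)\,\theta_\kappa(2v).\label{riemann}
\end{gather}
The first follows by summing over $\delta$ and the second is Riemann's addition formula. Together they give, for $s=p\cdot\Theta$ and $t=q\cdot\Theta$,
\begin{equation}
s(u+v)\,t(u-v)=2^{-g}\sum_\kappa Q_\kappa(p,q)\,\theta_\kappa(2u)\,\theta_\kappa(2v).\label{hirota}
\end{equation}

\subsection{The coefficients}\label{coeff}

Let $z,w$ be distinct points of $C$. Each is given a local coordinate $\zeta$ vanishing there, which we use to evaluate differentials. Write
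\[
\partial_z=\sum_i\omega_i(z)\frac{\partial}{\partial u_i},
\]
a constant vector field on $\C^g$, and similarly $\partial_w$. Hirota's operators $D_z$, $D_w$ are the same derivatives in the variable $v$: for example $D_z^2(s\cdot t)$ means the second derivative of $s(u+v)t(u-v)$ at $v=0$, which is $t\,\partial_z^2s-2\,\partial_zs\,\partial_zt+s\,\partial_z^2t$.

Let $\Omega$ be the normalized bidifferential of the second kind~\cite{Fay}. It is symmetric, and $\Omega(\cdot,z)$ has zero $A$-periods, $B$-periods $2\pi i\,\omega_j(z)$, and a single pole with expansion $(\zeta^{-2}+\beta(z)+O(\zeta))d\zeta$. We define
\begin{alignat}{2}
r_\kappa(z)&=\beta(z)+\frac{\partial_z^2\theta_\kappa}{\theta_\kappa}&\qquad&(\kappa\text{ even}),\label{reven}\\
r_\kappa(z)&=\beta(z)+\frac{\partial_z^2\partial_w\theta_\kappa+2\,\Omega(z,w)\,\partial_z\theta_\kappa}{\partial_w\theta_\kappa}&&(\kappa\text{ odd}).\label{rodd}
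\end{alignat}
Except in Section~\ref{null}, \emph{we assume that $\theta_\kappa\ne0$ for all even $\kappa$. When dealing with odd degree we also assume that $\partial_w\theta_\kappa\ne0$ for all odd $\kappa$.} Both conditions hold for general $C$ and $w$.

For even $\kappa$ there are two ways to view $r_\kappa$. It is the constant term on the diagonal in the square of the Green's function of the Dirac operator~\cite[Corollary~2.12]{Fay}, so that $6r_\kappa$ is a projective connection which depends only on the spin structure. Alternatively, identify $1$-forms on Teichm\"uller space with quadratic differentials so that $d\tau_{ij}=2\pi i\,\omega_i\omega_j$. The heat equation for $\theta_\kappa$ then says that $r_\kappa-\beta=2\,d\log\theta_\kappa$.

\section{Integrable systems}\label{systems}

Let $\N$ be the moduli space of semistable rank $2$ bundles $E$ with $\Lambda^2E$ trivial and $\LL$ the ample generator of its Picard group. At a stable bundle the residue pairing identifies the cotangent space with the space $H^0(C,\End_0E\otimes K)$ of Higgs fields, and the $3g-3$ components of $\tr\Phi^2\in H^0(C,K^2)$ are the commuting Hamiltonians of~\cite{H87}.

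The Jacobian maps to $\N$ by $L\mapsto L\oplus L^*$, with image the Kummer variety. Beauville~\cite{B88,B91} proved that pulling back gives an isomorphism from $H^0(\N,\LL)$ to the theta functions of order two, and that
\begin{equation}
\dim H^0\big(\N,\LL^2\big)=2^{g-1}(2^g+1),\label{dim}
\end{equation}
the number of even spin structures. Let $x_\sigma$ be the section which pulls back to $\Theta_\sigma$. The map $x\colon\N\to{\rm P}^{2^g-1}$ is an isomorphism for $g=2$~\cite{NR69} and an embedding if $C$ is not hyperelliptic~\cite{BV96,GI}, so under our assumption it is always an embedding. If $x\in\C^{2^g}$ represents a stable bundle $E$ and $p\cdot x=0$, then $p\cdot dx$ is a cotangent vector at $E$, and every Higgs field on $E$ arises this way. The problem is to express $\tr\Phi^2$ in terms of $x$ and $p$.

In genus $2$ the answer was proposed by van Geemen and Previato~\cite{GP} and completed by Gaw\c edzki and Tran-Ngoc-Bich~\cite{GT} and by van Geemen and de Jong~\cite{GJ}. The last of these papers also computes the connection of~\cite{H90}, by a comparison with the abelian heat equation along the Kummer surface, and we borrow from it the idea of working there. For genus $2$ and odd degree the formula is in~\cite{BEHLV}. In genus $3$, Hitchin~\cite{H21,H22} describes $\tr\Phi^2$ on a very stable bundle by means of the net of quadrics which Pauly~\cite{P02} attaches to it. In arbitrary genus there are descriptions in auxiliary parameters, notably Krichever's Lax equations~\cite{Kr} and Bernard's form of the connection~\cite{Be}, but I know of no formula in the coordinates $x$ beyond genus $2$.

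\section{Currents}
\subsection{The loop algebra}

We use the standard description of bundles by loop groups, for which see~\cite{BL,BF}. Let $\BB$ be the space of ${\rm SL}(2,\C)$-bundles, stable or not, with trivializations on the formal discs at $z$ and $w$. Regluing at either point gives an action of the loop group on $\BB$, which lifts to an action of its central extension on $\LL$. For $X\in\mathfrak{sl}(2,\C)$ the loop $X\zeta^n$ at $z$ therefore defines a derivation $X_n$ of the sheaf of algebras $\bigoplus_k\LL^k$, and on $\LL^k$
\begin{equation}
[X_m,Y_n]=[X,Y]_{m+n}+km\tr(XY)\,\delta_{m+n,0}.\label{km}
\end{equation}
There are similar operators $X_n^w$ at $w$, which commute with these.

Call a section \emph{invariant at $z$} if it is annihilated by all $X_n$ with $n\ge0$, which means that it does not depend on the trivialization there. The global sections of $\LL^k$ invariant at both points form $H^0(\N,\LL^k)$~\cite{BL}.

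With $e,f,h$ the usual basis of $\mathfrak{sl}(2,\C)$, define the Sugawara operator and its polarization by
\begin{align*}
S&=e_{-1}f_{-1}+f_{-1}e_{-1}+\tfrac12h_{-1}^2,\\
\Gamma(s,t)&=(e_{-1}s)(f_{-1}t)+(f_{-1}s)(e_{-1}t)+\tfrac12(h_{-1}s)(h_{-1}t).
\end{align*}
The vector field $X_{-1}$ projects, up to sign, to the class of $X/\zeta$ in $H^1(C,\End_0E)$, whose pairing with a Higgs field is $\tr(X\Phi(z))$. So at a point where a section $s$ vanishes and $ds$ is the pull-back of a cotangent vector $\Phi$, we have
\begin{equation}
\Gamma(s,s)=\tr\Phi(z)^2.\label{gamma}
\end{equation}

The following property of level one is well known~\cite{FK}.

\begin{Proposition}\label{levelone}
If $s$ is a global section of $\LL$ on $\BB$ which is invariant at $z$, then $e_{-1}^2s=0$ and $Ss=\frac32h_{-1}^2s$.
\end{Proposition}
\begin{proof}
The elements $f_1$, $e_{-1}$ and $[f_1,e_{-1}]=1-h_0$ span the Lie algebra of a subgroup ${\rm SL}(2,\C)$ of the extended loop group. The section $s$ is annihilated by $f_1$ and has weight $1$. On each orbit it is thus a highest weight vector of weight $1$ in the space of regular functions on ${\rm SL}(2,\C)$, so $e_{-1}^2s=0$. Applying $f_0$ gives $(h_{-1}e_{-1}+e_{-1}h_{-1})s=0$, and applying it again gives $(e_{-1}f_{-1}+f_{-1}e_{-1})s=h_{-1}^2s$.
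\end{proof}

\subsection{A bilinear operator}

Away from the zeros of $s$, the expression $\Gamma(s,s)$ depends on the trivialization. This can be corrected: for sections $s,t$ of $\LL$ define
\begin{equation}
B(s,t)=\Gamma(s,t)-\tfrac16\,(s\,St+t\,Ss).\label{defB}
\end{equation}
Note that $B(s,s)=\Gamma(s,s)$ wherever $s$ vanishes, and that
\begin{equation}
X^w_nB(s,t)=B(X^w_ns,t)+B(s,X^w_nt).\label{leibniz}
\end{equation}

\begin{Proposition}\label{invariant}
If $s$ and $t$ are invariant at $z$, so is $B(s,t)$. In particular, if $s,t\in H^0(\N,\LL)$ then $B(s,t)\in H^0(\N,\LL^2)$.
\end{Proposition}
\begin{proof}
Let $J^1,J^2,J^3$ be an orthonormal basis for the trace form, so that $S=\sum_i(J^i_{-1})^2$ and $\sum_i[[X,J^i],J^i]=4X$. By \eqref{km},
\[
X_0Y_{-1}s=[X,Y]_{-1}s,\qquad X_1Y_{-1}s=\tr(XY)s,\qquad X_nY_{-1}s=0\quad(n\ge2).
\]
It follows that $X_n$ annihilates $\Gamma(s,t)$ and $Ss$ for $n=0$ and $n\ge2$, while
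\[
X_1\Gamma(s,t)=s\,X_{-1}t+t\,X_{-1}s,\qquad X_1Ss=(4+2)X_{-1}s.
\]
Hence $X_1B(s,t)=0$. The last statement follows from \eqref{leibniz}.
\end{proof}

\begin{Remark}
We have $-B(s,t)/4=(s\,St+t\,Ss)/6-S(st)/8$. This is the stress tensor of the coset construction of Goddard, Kent and Olive~\cite{GKO} for ${\rm SU}(2)_1\times{\rm SU}(2)_1/{\rm SU}(2)_2$, which is the theory of a free spinor field. We make no use of that fact, but it explains why spin structures and the Dirac operator appear.
\end{Remark}

\subsection{The Kummer variety}

For $u\in\C^g$ let $L_u$ be the line bundle whose sections are functions on the universal cover of $C$ with multipliers $1$ along $A_j$ and $e^{2\pi iu_j}$ along $B_j$. Its class in the Jacobian is $u$. A choice of lifts of $z$ and $w$ trivializes $E_u=L_u\oplus L_u^*$ near both points, and we obtain a map $\C^g/\Z^g\to\BB$ which we call the \emph{slice}. On it we trivialize $\LL$ so that $x=\Theta(u)$.

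Put $a=h_{-1}$ and $b=h^w_{-1}$, and abbreviate $\beta=\beta(z)$, $\Omega=\Omega(z,w)$.

\begin{Proposition}\label{wick}
If $s\in H^0(\N,\LL)$, then on the slice $as=\partial_zs$, $bs=\partial_ws$ and
\[
a^2s=\partial_z^2s+2\beta s,\qquad abs=\partial_z\partial_ws+2\Omega s,\qquad
a^2bs=\partial_z^2\partial_ws+2\beta\,\partial_ws+4\Omega\,\partial_zs.
\]
\end{Proposition}
\begin{proof}
Let $\eta$ be a meromorphic function on the universal cover with $d\eta=-\Omega(\cdot,z)$. Away from $z$, the transformation $\exp(\varepsilon\eta h)$ is an isomorphism from $E_u$ to $E_{u-\varepsilon\omega(z)}$. So regluing by its expansions at $z$ and $w$ preserves the slice and translates $u$ in the direction $\omega(z)$. The corresponding operator is
\[
a-\beta h_1-\Omega h^w_1+\cdots,
\]
where the omitted terms involve only $h_n$, $h_n^w$ with $n=0$ or $n\ge2$. It acts along the slice as $\partial_z+\phi$ for some holomorphic function $\phi$ on $\C^g/\Z^g$. (The opposite convention for regluing is accommodated by replacing $u$ by $-u$, which leaves $\Theta$ unchanged.) The omitted terms annihilate $s$, $as$, $bs$ and $abs$, so if $t$ is any of these sections then on the slice
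\begin{equation}
at=(\partial_z+\phi)t+\beta\,h_1t+\Omega\,h_1^wt.\label{rec}
\end{equation}

We claim that $\phi=0$. Taking $t=s$ gives $\phi=as/s-\partial_z\log s$. Multiplication by $\exp(2\pi i\int\omega_j)$ identifies $L_u$ with $L_{u+\tau_j}$, where $\tau_j$ is the $j$th column of $\tau$. The points $u$ and $u+\tau_j$ of the slice therefore differ by a diagonal change of trivialization which is independent of $u$. Since $h_nas=2\delta_{n,1}s$ for $n\ge0$, this alters $as/s$ by a constant, and $\partial_z\log s$ also changes by a constant. So the derivatives of $\phi$ are holomorphic functions on the Jacobian. Then $\phi$ is affine linear and, being periodic under $\Z^g$, constant. The point $u=0$ is the trivial bundle and is fixed by the constant group ${\rm SL}(2,\C)$ acting at both $z$ and $w$, so there $X\mapsto X_{-1}s$ is an invariant linear form on $\mathfrak{sl}(2,\C)$ and hence zero. Also $\partial_zs(0)=0$ because $s$ is even. Choosing $s(0)\ne0$ we get $\phi=0$.

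Thus $as=\partial_zs$, and by symmetry $bs=\partial_ws$. The other three formulas are \eqref{rec} for $t=as$, $bs$, $abs$, using $[h_1,a]=[h_1^w,b]=2$.
\end{proof}

The constant diagonal matrices fix each point of the slice. They act trivially on the fibre of $\LL$ there, because some $x_\sigma$ is non-zero. A section with non-zero weight under $h_0+h_0^w$ therefore vanishes on the slice. Now let $s,t$ be global sections of $\LL$, invariant at $z$ and of weight zero. Then $e_{-1}s$ and $f_{-1}s$ vanish on the slice, and Proposition~\ref{levelone} reduces \eqref{defB} there to
\begin{equation}
B(s,t)=-\tfrac14\big(t\,a^2s-2(as)(at)+s\,a^2t\big).\label{slice}
\end{equation}

\section{Families of quadrics}
\subsection{Even degree}

\begin{Theorem}\label{even}
Let $C$ be a curve of genus $g\ge2$ with no vanishing even theta constant. Let $E$ be a stable rank $2$ bundle with trivial determinant and coordinates $x$, and let $\Phi=p\cdot dx$ where $p\cdot x=0$. Then
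\[
\tr\Phi^2=-2^{-g}\sum_{\kappa\ {\rm even}}r_\kappa\,Q_\kappa(x)\,Q_\kappa(p)
=-2^{1-g}\sum_{\kappa\ {\rm even}}d\log\theta_\kappa\;Q_\kappa(x)\,Q_\kappa(p).
\]
\end{Theorem}
\begin{proof}
We show that for all $p,q\in\C^{2^g}$
\begin{equation}
B(p\cdot x,q\cdot x)=-2^{-g}\sum_{\kappa\ {\rm even}}r_\kappa(z)\,Q_\kappa(x)\,Q_\kappa(p,q).\label{Beven}
\end{equation}
Both sides lie in $H^0(\N,\LL^2)$ by Proposition~\ref{invariant}. By \eqref{riemann}, $Q_\kappa(x)$ restricts on the slice to $\theta_\kappa\,\theta_\kappa(2u)$. For even $\kappa$ these functions are linearly independent, so by \eqref{dim} restriction to the slice is injective on $H^0(\N,\LL^2)$, and it is enough to check \eqref{Beven} there.

Put $s=p\cdot x$ and $t=q\cdot x$. By \eqref{slice}, Proposition~\ref{wick} and \eqref{hirota},
\[
B(s,t)=-\tfrac14D_z^2(s\cdot t)-\beta st
=-2^{-g}\sum_{\kappa\ {\rm even}}Q_\kappa(p,q)\,\theta_\kappa(2u)\big(\partial_z^2\theta_\kappa+\beta\theta_\kappa\big)
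\]
on the slice, and this is the restriction of the right-hand side of \eqref{Beven}.

At $E$ the section $s$ vanishes, so $B(s,s)=\tr\Phi(z)^2$ by \eqref{gamma}. This gives the first expression. The coefficient of $\beta$ in it is $-(p\cdot x)^2=0$ by \eqref{fierz}, which gives the second.
\end{proof}

\begin{Remark}
The formula is unchanged if $x$ and $p$ are interchanged. In genus $2$ this is the symmetry discovered in~\cite{GT}.
\end{Remark}

\subsection{Odd degree}\label{odddeg}

Let $\N'$ be the moduli space of stable rank $2$ bundles with determinant $\mathcal O(w)$. A point of $\BB$ consists of a bundle $E$ with, in particular, a frame $v_1,v_2$ near $w$, and it defines a bundle $E'\supset E$ with determinant $\mathcal O(w)$, generated near $w$ by $\zeta^{-1}v_1$ and $v_2$. Put
\[
y=e^w_{-1}x.
\]
The loops at $w$ which preserve $E'$ form a connected group, whose Lie algebra is spanned by the $e_n^w$, $h_{n+1}^w$, $f_{n+2}^w$ with $n\ge-1$. We have $h_0^wy=2y$ and $f_1^wy=x$, and by \eqref{km} and Proposition~\ref{levelone} the rest of these operators annihilate $y$. So the span of $x$ and $y$ depends only on $E'$.

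The linear combinations of $x$ and $y$ are the coordinates of the subsheaves of $E'$ with quotient $\C_w$. If $E'$ is stable these are all semistable, so $x$ and $y$ are independent and span a line in ${\rm P}^{2^g-1}$, the \emph{Hecke line} of $E'$. We thus have a map from $\N'$ to the Grassmannian of lines, with Pl\"ucker coordinates $Q_\kappa(x,y)$, $\kappa$ odd. A cotangent vector to the Grassmannian is $p\cdot dx+q\cdot dy$, where $p$ and $q$ both annihilate $x$ and $y$, and it pulls back to a Higgs field on $E'$.

\begin{Theorem}\label{odd}
Suppose that $\theta_\kappa\ne0$ for even $\kappa$ and $\partial_w\theta_\kappa\ne0$ for odd $\kappa$. Let $E'\in\N'$ have Hecke line spanned by $x,y$. Then every Higgs field on $E'$ has the form $\Phi=p\cdot dx+q\cdot dy$, and
\[
\tr\Phi^2=-2^{-g}\sum_{\kappa}r_\kappa\big(Q_\kappa(x)Q_\kappa(p)+2\,Q_\kappa(x,y)Q_\kappa(p,q)+Q_\kappa(y)Q_\kappa(q)\big),
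\]
where the sum is over all $2^{2g}$ spin structures.
\end{Theorem}
\begin{proof}
Let $U$ be the space of linear maps $\rho$ from $\mathfrak{sl}(2,\C)$ to the sections of $\LL^2$ on $\BB$ invariant at $z$, such that $Y_0^w\rho(X)=\rho([Y,X])$ and $Y^w_n\rho(X)=0$ for $n\ge1$. It is the space of conformal blocks of level two with the adjoint representation at $w$, and by the Verlinde formula its dimension is $2^{g-1}(2^g-1)$, the number of odd spin structures~\cite{P96}.

Take any $p,q\in\C^{2^g}$ and put $s=p\cdot x$, $t=q\cdot x$. Since $Y_1^wX_{-1}^wx=\tr(XY)x$, it follows from skew-symmetry, \eqref{leibniz} and Proposition~\ref{invariant} that
\[
\rho_\kappa(X)=Q_\kappa(X^w_{-1}x,x)\quad(\kappa\text{ odd}),\qquad
\rho(X)=B(X^w_{-1}s,t)-B(s,X^w_{-1}t)
\]
are elements of $U$. Differentiating \eqref{riemann} in $v$ shows that $\rho_\kappa(h)=\theta_\kappa(2u)\,\partial_w\theta_\kappa$ on the slice. These functions are independent, so the $\rho_\kappa$ are a basis of $U$, and an element of $U$ is determined by the restriction to the slice of its value on $h$.

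The sections $bs$ and $bt$ have weight zero, so \eqref{slice} applies to both terms of $\rho(h)$. With Proposition~\ref{wick} and \eqref{hirota} it gives on the slice
\begin{align*}
\rho(h)&=-\tfrac14\big(D_z^2D_w+4\beta D_w+8\Omega D_z\big)(s\cdot t)\\
&=-2^{1-g}\sum_{\kappa\ {\rm odd}}Q_\kappa(p,q)\,\theta_\kappa(2u)\big(\partial_z^2\partial_w\theta_\kappa+\beta\,\partial_w\theta_\kappa+2\Omega\,\partial_z\theta_\kappa\big).
\end{align*}
Therefore $\rho=-2^{1-g}\sum_{\kappa\ {\rm odd}} r_\kappa(z)Q_\kappa(p,q)\rho_\kappa$, and evaluating on $e$,
\[
B(p\cdot y,q\cdot x)-B(p\cdot x,q\cdot y)=2^{1-g}\sum_{\kappa\ {\rm odd}}r_\kappa(z)\,Q_\kappa(x,y)\,Q_\kappa(p,q).
\]
Applying $e^w_{-1}$ to \eqref{Beven} gives the sum of the two terms on the left, and applying it twice gives $2B(p\cdot y,q\cdot y)$. The outcome is that, if each of $x',x''$ stands for either $x$ or $y$,
\begin{equation}
B(p\cdot x',q\cdot x'')=-2^{-g}\sum_\kappa r_\kappa(z)\,Q_\kappa(x',x'')\,Q_\kappa(p,q).\label{Ball}
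\end{equation}

Now suppose that $p,q$ annihilate the Hecke line of $E'$. The section $p\cdot x+q\cdot y$ vanishes at the given point of $\BB$, its derivative is the pull-back of $\Phi$, and $E'=E$ near $z$. So \eqref{gamma} and \eqref{Ball} give the formula at every $z\ne w$.

Finally, the Pl\"ucker coordinates $Q_\kappa(x,y)=-\rho_\kappa(e)$ are independent, since an element of $U$ is determined by its value on $e$. They are sections of the ample generator $\LL'$ of the Picard group of $\N'$, and $\dim H^0(\N',\LL')=2^{g-1}(2^g-1)$~\cite{B88,B91}, so they are a basis. As $\LL'$ is very ample~\cite{BV99}, the map to the Grassmannian is an embedding, and every Higgs field has the stated form.
\end{proof}

\begin{Remark}
For odd $\kappa$, put $\omega_\kappa(z)=\partial_z\theta_\kappa$. Then $r_\kappa$ has principal part $2\zeta^{-2}+2(\omega_\kappa'/\omega_\kappa)(w)\,\zeta^{-1}$ at $w$, whereas $\tr\Phi^2$ is regular. So the sums
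\[
\sum_{\kappa\ {\rm odd}}Q_\kappa(x,y)Q_\kappa(p,q),\qquad
\sum_{\kappa\ {\rm odd}}\frac{\omega_\kappa'(w)}{\omega_\kappa(w)}\,Q_\kappa(x,y)Q_\kappa(p,q)
\]
must vanish. In genus $2$ we are dealing with lines in ${\rm P}^3$ and $p\wedge q$ is dual to $x\wedge y$. If $\lambda_1,\dots,\lambda_6$ are the branch points and $w$ lies over $\lambda$, the two conditions become $\sum X_i^2=0$ and $\sum X_i^2/(\lambda-\lambda_i)=0$ in suitably scaled Pl\"ucker coordinates $X_i$. The first is the Klein quadric, and together they give the intersection of quadrics of~\cite{NR69} which is the starting point of~\cite{H21}.
\end{Remark}

\section{Quantization}
\subsection{The connection}

A holomorphic function $P(x)$, locally defined and homogeneous of degree $k$, restricts to a local section of $\LL^k$ on $\N$. Likewise a function $P(x,y)$ which is homogeneous of degree $m$ in the Pl\"ucker coordinates gives a section of $(\LL')^m$ on $\N'$, and we then put $k=2m$. Since both moduli spaces are embedded, all local sections arise like this. In the two cases define
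\begin{align*}
\Delta_\kappa&=2^{-g}\,Q_\kappa(x)\,Q_\kappa\big(\tfrac{\partial}{\partial x}\big),\\
\Delta_\kappa&=2^{-g}\Big(Q_\kappa(x)\,Q_\kappa\big(\tfrac{\partial}{\partial x}\big)
+2\,Q_\kappa(x,y)\,Q_\kappa\big(\tfrac{\partial}{\partial x},\tfrac{\partial}{\partial y}\big)
+Q_\kappa(y)\,Q_\kappa\big(\tfrac{\partial}{\partial y}\big)\Big),
\end{align*}
where in the first case only the even $\kappa$ occur. By \eqref{fierz} and Euler's identity, $\sum_\kappa\Delta_\kappa P=k(k-1)P$.

Write $t_i$ for the variables of $P$, and $P_i$, $P_{ij}$ for its partial derivatives. The chain rule gives $SP=\sum P_i\,St_i+\sum P_{ij}\,\Gamma(t_i,t_j)$. Substituting \eqref{defB} and using $\sum_jP_{ij}t_j=(k-1)P_i$ together with \eqref{Beven} or \eqref{Ball}, we get
\begin{equation}
SP=\frac{k+2}{3}\sum_iP_i\,St_i-\sum_\kappa r_\kappa(z)\,\Delta_\kappa P.\label{chain}
\end{equation}

Now let the curve vary. Regluing the disc at $z$ by a vector field with a simple pole defines a tangent vector $\xi_z$ to Teichm\"uller space, and these vectors span the tangent space. In odd degree we include the point $w$ and its local coordinate among the parameters. Because the bundle is trivialized on the disc, $\xi_z$ lifts to a derivation $L$ of $\bigoplus_k\LL^k$, the Virasoro generator of degree $-2$. It satisfies $[L,X_n]=-nX_{n-2}$ and commutes with the $X^w_n$. The projectively flat connection on conformal blocks~\cite{TUY} is, up to the addition of a scalar,
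\begin{equation}
\nabla_{\xi_z}=L-\frac{1}{2(k+2)}\,S,\label{tuy}
\end{equation}
and this is the heat operator which defines Hitchin's connection~\cite{H90,La,BF}.

Put $\vartheta_\kappa=\theta_\kappa$ for even $\kappa$ and $\vartheta_\kappa=\partial_w\theta_\kappa$ for odd $\kappa$.

\begin{Theorem}\label{conn}
For every $g\ge2$ and every positive level $k$, under the assumptions of Section~\ref{coeff}, Hitchin's projective connection is given in both even and odd degree by
\[
\nabla P=dP+\frac{1}{k+2}\sum_\kappa d\log\vartheta_\kappa\;\Delta_\kappa P,
\]
where $d$ is the derivative in the parameters of the curve, with $x$ and $y$ held fixed.
\end{Theorem}
\begin{proof}
We first show that the coordinates are covariant constant. Rauch's variational formulas read
\[
\xi_z\,\omega_i(w)=c\,\Omega(z,w)\,\omega_i(z),\qquad \xi_z\tau_{ij}=2\pi i\,c\,\omega_i(z)\omega_j(z),
\]
the second being a $B$-period of the first. Here $c$ is a universal constant which depends on the conventions, and the argument will determine it.

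Regluing the disc does not change the multipliers of $L_u$. So $L$ is tangent to the family of slices and acts there as $\xi_z+\psi$, where $\xi_z$ is taken at constant $u$ and $\psi$ is a function. The heat equation gives $\xi_z\Theta=(c/4)\partial_z^2\Theta$. For $s=p\cdot x$ with $p$ constant, \eqref{tuy} and Propositions~\ref{levelone} and~\ref{wick} then give on the slice
\[
\nabla_{\xi_z}s=\frac{c-1}{4}\,\partial_z^2s+\Big(\psi-\frac\beta2\Big)s.
\]
If $t$ is another such section, it follows that $t\nabla_{\xi_z}s-s\nabla_{\xi_z}t=\frac14(c-1)\,\partial_zG$ with $G=D_z(s\cdot t)$. Both $G$ and the left-hand side are theta functions of order four, and we can choose $s,t$ with $G\ne0$. But $\partial_zG/G$ changes by $-8\pi i\,\omega_j(z)$ under $u\mapsto u+\tau_j$, so $\partial_zG$ is not a theta function of order four. Hence $c=1$. Then $\psi-\beta/2$ is a holomorphic function on the Jacobian and so is independent of $u$. Subtracting $k$ times this scalar from $L$ leaves it a derivation and does not affect the projective connection. Since a section of $\LL$ is determined by its restriction to the slice, we then have $Lx=Sx/6$, and applying $e^w_{-1}$ gives $Ly=Sy/6$.

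Consequently $LP=\xi_zP+\frac16\sum P_i\,St_i$, and by \eqref{chain}
\[
\nabla_{\xi_z}P=\xi_zP+\frac{1}{2(k+2)}\sum_\kappa r_\kappa(z)\,\Delta_\kappa P.
\]
With $c=1$, the heat equation and Rauch's formulas give
\[
\xi_z\theta_\kappa=\tfrac12\partial_z^2\theta_\kappa,\qquad
\xi_z(\partial_w\theta_\kappa)=\tfrac12\partial_z^2\partial_w\theta_\kappa+\Omega(z,w)\,\partial_z\theta_\kappa .
\]
Comparing with \eqref{reven} and \eqref{rodd}, we see that $r_\kappa=\beta+2\,\xi_z\log\vartheta_\kappa$ for both parities. The term in $\beta$ contributes only a scalar, since $\sum\Delta_\kappa=k(k-1)$.
\end{proof}

\begin{Remark}
On polynomials of degree $k$ the $\Delta_\kappa$ are matrices with rational entries which do not depend on the curve. The theorem implies that the polynomials which vanish on $\N$ are preserved by $\nabla$, so it also describes how the equations of the moduli space vary with $C$.
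\end{Remark}

\subsection{The critical level}

For $k=-2$ our functions are sections of the square root of the canonical bundle of $\N$ or $\N'$. The operator $S$ now preserves invariance at $z$, and as $z$ varies it gives the commuting quantum Hamiltonians of Beilinson and Drinfeld~\cite{BD}. To a projective connection $R$, that is to the oper $d^2/d\zeta^2+R/2$, they attach the system of equations $(S+R(z))P=0$, $z\in C$, and this is its Hecke eigensheaf (see~\cite{Fr} for the normalization).

\begin{Proposition}
On the stable locus, the Beilinson--Drinfeld system of the projective connection $R$ is
\[
\sum_\kappa(6r_\kappa-R)\,\Delta_\kappa P=0,
\]
where $P$ is homogeneous of degree $-2$.
\end{Proposition}
\begin{proof}
The first term in \eqref{chain} vanishes, so $S=-\sum r_\kappa(z)\Delta_\kappa$. Also $\sum\Delta_\kappa=k(k-1)=6$.
\end{proof}

\subsection{Vanishing theta constants}\label{null}

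Theorem~\ref{even} appears to have poles where a theta constant vanishes. The connection shows how to remove them.

\begin{Proposition}
There are holomorphic functions $f_\kappa$ on Teichm\"uller space, for $\kappa$ even, and a holomorphic frame $\varphi_\kappa$ for the bundle with fibre $H^0(\N,\LL^2)$, such that $f_\kappa^2=\theta_\kappa$ and $Q_\kappa(x)=f_\kappa\varphi_\kappa$. On every curve of genus $g\ge2$, a Higgs field $\Phi=p\cdot dx$ satisfies
\[
\tr\Phi^2=-2^{2-g}\sum_{\kappa\ {\rm even}}df_\kappa\;\varphi_\kappa\,Q_\kappa(p).
\]
\end{Proposition}
\begin{proof}
The matrices of the $Q_\kappa$ are signed permutation matrices, orthogonal for the trace form, so $\Delta_\kappa Q_{\kappa'}=2\delta_{\kappa\kappa'}Q_\kappa$. For $k=2$ the connection of Theorem~\ref{conn} is therefore
\[
\nabla Q_\kappa(x)=\tfrac12\,d\log\theta_\kappa\;Q_\kappa(x),
\]
defined on the dense open set where no even theta constant vanishes. It is flat, with local flat frame $\theta_\kappa^{-1/2}Q_\kappa(x)$.

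Near any point of Teichm\"uller space, Hitchin's projective connection is represented by a holomorphic connection $\nabla'$, and on the open set $\nabla'=\nabla+\alpha$ for a scalar $1$-form $\alpha$. Some $\theta_\kappa^2=Q_\kappa(\Theta(0))$ is non-zero at the point, and then so is the section $Q_\kappa(x)$. Applying $\nabla'$ to this section shows that $\alpha$ extends holomorphically. So $\nabla$ extends to a flat connection on all of Teichm\"uller space, which is simply connected, and a local flat frame $\theta_\kappa^{-1/2}Q_\kappa(x)$ continues to a global one $\varphi_\kappa$. By analytic continuation $Q_\kappa(x)=f_\kappa\varphi_\kappa$ everywhere, with $f_\kappa$ holomorphic and $f_\kappa^2=\theta_\kappa$.

Now $r_\kappa Q_\kappa(x)=(\beta f_\kappa+4\,df_\kappa)\varphi_\kappa$. After this substitution both sides of \eqref{Beven} are holomorphic on Teichm\"uller space, so the identity holds for all curves, and we conclude as in Theorem~\ref{even}.
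\end{proof}

\begin{Remark}
The existence of the square roots $f_\kappa$ is known~\cite{Ts}. Up to scale the $\varphi_\kappa$ are the Pfaffian sections of~\cite{B91}, which Belkale~\cite{Bk} showed to be projectively flat.
\end{Remark}

\section{Genus 3 curves}

We return to the case studied in~\cite{H21}, where $C$ is a smooth plane quartic and $\N$ is the Coble quartic hypersurface $F(x)=0$ in ${\rm P}^7$~\cite{NR87}. No even theta constant vanishes and the products $\omega_i\omega_j$ are a basis of $H^0(C,K^2)$. By Theorem~\ref{even} the six Hamiltonians are, up to constant factors,
\[
H_{ij}(x,p)=\sum_{\kappa\ {\rm even}}\frac{1}{\theta_\kappa}\frac{\partial^2\theta_\kappa}{\partial u_i\partial u_j}\;Q_\kappa(x)\,Q_\kappa(p),\qquad 1\le i\le j\le3 .
\]
For fixed $x$ these quadratic forms on the six-dimensional space $\{p\cdot x=0\}/\C\,dF(x)$ are the family of quadrics of~\cite{H21}, now for an arbitrary stable bundle. But the formula makes sense for any $x$, and integrability persists.

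\begin{Theorem}
In genus $3$, the connection $d+\hbar\sum_\kappa d\log\theta_\kappa\,\Delta_\kappa$ on functions on $\C^8$ is flat for every $\hbar\in\C$. The seven functions $H_{ij}(x,p)$ and $F(x)F(p)$ form a completely integrable system on $T^*{\rm P}^7$.
\end{Theorem}
\begin{proof}
The form $A=\sum d\log\theta_\kappa\,\Delta_\kappa$ is closed, so the curvature is $\hbar^2A\wedge A$. For $k\le3$ the polynomials of degree $k$ inject into $H^0(\N,\LL^k)$. By Theorem~\ref{conn} and projective flatness, each commutator $[A(\xi),A(\xi')]$ acts on them as a scalar, and this is zero because a commutator has trace zero. The commutator is a differential operator of order at most three which annihilates all polynomials of degree at most three, so it vanishes. This proves flatness, and taking symbols shows that the $H_{ij}$ Poisson-commute on $T^*\C^8$.

The space $T^*{\rm P}^7$ is the quotient of $\{p\cdot x=0,\ x\ne0\}$ by $(x,p)\mapsto(\lambda x,\lambda^{-1}p)$, and all seven functions descend to it. Let $H$ be one of the $H_{ij}$. At a stable point of $\N$, adding a multiple of $dF(x)$ to $p$ does not change the Higgs field, so the bracket $\{H,F(x)\}$ vanishes when $F(x)=p\cdot x=0$. These two equations define a reduced and irreducible complete intersection, and the bracket has bidegree $(5,1)$, so
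\[
\{H,F(x)\}=F(x)M(x,p)+(p\cdot x)F_1(x)
\]
with $M$ bilinear and $F_1$ quartic. The finite Heisenberg group generated by the transformations $x_\sigma\mapsto(-1)^{\sigma\cdot\delta}x_{\sigma+\epsilon}$, acting in the same way on $p$, preserves $H$, $F$ and $p\cdot x$. By averaging we may suppose that it preserves $M$. It acts irreducibly on $\C^8$, so $M$ is a multiple of $p\cdot x$. Thus $\{H,F(x)\}$ is divisible by $p\cdot x$. Since $H$ is symmetric in $x$ and $p$, so is $\{H,F(p)\}$, and hence $H$ commutes with $F(x)F(p)$ on $T^*{\rm P}^7$.

It remains to check independence. At a general point of the hypersurface $F(x)=0$ in $T^*{\rm P}^7$ we have $F(p)\ne0$, so the derivative of $F(x)F(p)$ is a non-zero conormal vector. On the hypersurface the $H_{ij}$ are pulled back from the cotangent bundle of the stable locus of $\N$, where they are independent~\cite{H87}.
\end{proof}

\begin{Remark}
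The zero set of the seventh Hamiltonian has two components, $F(x)=0$ and $F(p)=0$. They are exchanged by the symmetry between $x$ and $p$, and each reduces to a copy of the Hitchin system. One lies over a Coble quartic in ${\rm P}^7$ and the other over a Coble quartic in the dual space, the same pair of hypersurfaces which Pauly~\cite{P02} showed to be projectively dual.
\end{Remark}

\end{document}
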